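\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\frg}{\mathfrak g}
\newcommand{\frm}{\mathfrak m}
\newcommand{\frn}{\mathfrak n}
\newcommand{\frp}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\gkd}{\operatorname{GKdim}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{definition}[Thm]{Definition}
\newtheorem{example}[Thm]{Example}
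\numberwithin{equation}{section}

\begin{document}

\title[Minimal Iwasawa modules]{Associated varieties and the minimal dimension of Iwasawa modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact $p$-adic Lie group with split semisimple Lie algebra. Ardakov and Wadsley bounded the Gelfand--Kirillov dimension of its infinite-dimensional admissible Banach representations from below by half the dimension of the minimal nilpotent orbit, and left open whether this bound is always attained. We show that it is not. For $\mathrm{Sp}_{2n}(\Zp)$ their bound is $n$, and we prove that the true minimum is $2n-1$. More generally, the minimum for $\mathrm{Sp}_{2n}(\cO_F)$ is $(2n-1)[F:\Qp]$ whenever $[F:\Qp]$ is odd, for every $p$ and with coefficients of characteristic $0$ or $p$. We also find gaps among the dimensions that occur for special linear groups. The proofs relate associated varieties to coadjoint orbits over a period ring.
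\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a compact $p$-adic Lie group with Lie algebra $\frg$. Let $k$ be a field of characteristic $p$ and $E$ a finite extension of $\Qp$. Finitely generated modules over the Iwasawa algebras $k[[G]]$ and $E[[G]]:=\cO_E[[G]][1/p]$ are dual to admissible smooth representations and admissible Banach representations of $G$, respectively. We call modules of both kinds \emph{Iwasawa modules}. The size of such a module $M$ is measured by its Gelfand--Kirillov (GK) dimension, also called its canonical dimension. This invariant is much studied in the $p$-adic Langlands program; see for example \cite{BHHMS,DPS,So,ZH}.

Suppose that $\frg$ is split semisimple, and let $2r$ be the least dimension of a nonzero coadjoint orbit. Ardakov and Wadsley \cite[Theorem A]{AW} proved, for very good $p$, that $\gkd M\ge r$ for every finitely generated $E[[G]]$-module $M$ of infinite dimension over $E$. Ardakov and Johansson \cite{AJ} extended this to arbitrary semisimple groups. In characteristic $p$, Ardakov \cite{Ar} and Timmins \cite{Ti} excluded modules of GK dimension one for large classes of groups. In type $A$ an induced module attains the bound $r$. Whether the bound is best possible in general is left open in \cite[\S1.2]{AW}.

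For highest weight modules the corresponding problem is well understood. Bai, Ma, Xiao and Xie \cite{BMXX}, extending work of Joseph \cite{Jo}, classified those of minimal GK dimension and found their associated varieties. Their approach has three steps. First, a small GK dimension forces the coadjoint orbit attached to the module to be the minimal orbit $\cO_{\min}$. Next, the associated variety lies in the intersection of $\overline{\cO}_{\min}$ with a linear subspace, and this intersection can be described explicitly. Finally, an integrality condition decides whether a minimal module can exist. In type $C_n$ there is none with integral weight, and the least positive GK dimension jumps from $n$ to $2n-1$ \cite[Table 1]{BMXX}.

We take up the analogous problem for Iwasawa modules and answer the question of Ardakov and Wadsley in the negative. The three steps above have loose counterparts in our proof. Here the orbit is attached to a character of the Lie lattice, and is defined over a period ring. The linear subspace is a Frobenius eigenspace, and the integrality condition concerns degrees on the Fargues--Fontaine curve.

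To state the results, suppose first that $G$ is uniform with Lie lattice $L$. Let $K$ be a complete algebraically closed valued field of characteristic $p$, and let $\chi:L\to1+\frm_K$ be a nontrivial continuous character. The leading term of $\chi-1$ determines a cone $Z(\chi)$ in the affine space that contains the associated varieties $V(M)$. The logarithm of the Teichm\"uller lift of $\chi$ is a linear form on $\frg$ with values in a period ring of characteristic zero. Let $\cO_\chi$ be its coadjoint orbit (see Definition \ref{def:char}).

\begin{thmA}[Theorem \ref{thm:av}]
Let $G$ be uniform and let $M$ be a finitely generated $k[[G]]$-module with $\gkd M>0$. Every irreducible component of $V(M)$ is contained in $Z(\chi)$ for some $\chi$ with
\[
\dim\cO_\chi\le2\gkd M.
\]
\end{thmA}

Let $F$ be an extension of $\Qp$ of finite degree $f$. The following is our main result. It has no hypothesis on $p$.

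\begin{thmA}[Theorem \ref{thm:C}]
Suppose that $\frg\simeq\mathfrak{sp}_{2n}(F)$, with $n\ge2$ and $f$ odd. The least GK dimension of an infinite-dimensional Iwasawa module, over either $k$ or $E$, is $(2n-1)f$.
\end{thmA}

For $F=\Qp$ we have $r=n$, so the bound of \cite{AW} is not attained for any $n\ge2$. In type $A$, where the bound is attained, the same method shows that a range of larger values is missing.

\begin{thmA}[Theorem \ref{thm:A}]
Suppose that $\frg\simeq\mathfrak{sl}_n(F)$ with $n\ge5$. An integer $e$ with $0<e<(2n-4)f$ is the GK dimension of an Iwasawa module if and only if $(n-1)f\le e\le nf$.
\end{thmA}

We do not determine the minimum for $\mathfrak{sp}_{2n}(F)$ with $f$ even, or outside types $A$ and $C$.

Section 2 collects the facts that we quote. Section 3 gives a lower bound for the number of independent functions on the orbit of a character. Theorem A is proved in Section 4, and Theorems B and C are deduced in Sections 5 and 6.

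\section{Notation and preliminaries}

\subsection{Uniform groups}\label{ss:unif}
Our reference is \cite{DDMS}. Every compact $p$-adic Lie group has an open normal uniform subgroup. Let $G$ be uniform with Lie lattice $L$, so that $[L,L]\subseteq pL$. Fix a basis $\xi_1,\dots,\xi_d$ of $L$, and put $g_i=\exp\xi_i$ and $G_\nu=\exp(p^\nu L)$. Then $(G_\nu,G_\nu)\subseteq G_{2\nu+1}$, and $\xi\mapsto\exp(p^\nu\xi)$ induces a $G$-equivariant homomorphism
\begin{equation}\label{eq:ab}
L/p^\nu L\longrightarrow G_\nu/G_{2\nu}.
\end{equation}

Let $\frm$ be the maximal ideal of $k[[G]]$. We have $g-1\in\frm^{p^\nu}$ for $g\in G_\nu$. For the $\frm$-adic filtration, $\gr k[[G]]$ is the polynomial ring $k[X]=k[X_1,\dots,X_d]$, where $X_i$ is the symbol of $g_i-1$.

We write $\delta_\xi$ for the image of $\xi\in L$ in a group algebra of the additive group $L$. Put
\[
S=k[[L]]=k[[y_1,\dots,y_d]],\qquad y_i=\delta_{\xi_i}-1,\qquad \frn=(y_1,\dots,y_d).
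\]
The group $G$ acts on the commutative ring $S$ through $\Ad$.

\subsection{GK dimensions and associated varieties}
Let $G$ be any compact $p$-adic Lie group, and let $\Omega$ be $k[[G]]$ or $E[[G]]$. For a nonzero finitely generated $\Omega$-module $M$, put
\[
\gkd M=\dim G-\min\{j\mid\operatorname{Ext}^j_\Omega(M,\Omega)\ne0\}.
\]
This number is unchanged by restriction to an open normal subgroup, and it is zero exactly when $M$ is finite-dimensional. If $G$ is uniform and $\Omega=k[[G]]$, the \emph{associated variety} $V(M)\subseteq\mathbb A^d_k$ is the support of the $k[X]$-module $\gr M=\bigoplus_j\frm^jM/\frm^{j+1}M$.

\begin{Lem}\label{lem:gk}\leavevmode
\begin{enumerate}
\item If $G$ is uniform and $\Omega=k[[G]]$, then $\gkd M=\dim V(M)$, and $\dim_kM/\frm^jM=O(j^{\gkd M})$.
\item If $\Omega=E[[G]]$ and $M_0$ is a finitely generated $\cO_E[[G]]$-lattice in $M$, then $\gkd M=\gkd(M_0/\frm_EM_0)$.
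\item The codimension of any $\Qp$-subalgebra of $\frg$ is the GK dimension of a finitely generated $\Omega$-module.
\end{enumerate}
\end{Lem}

\begin{proof}
For (1), see \cite[\S2]{Ti} and use the Hilbert polynomial of $\gr M$. For (2), see \cite[Proposition 2.18]{EP} and \cite[Remark 3.1.4]{Pan}. For (3), choose a closed subgroup $H$ with the given Lie algebra and induce the trivial module from $H$. Since $\Omega$ is faithfully flat over the Iwasawa algebra of $H$, the first nonzero Ext group has degree $\dim H$.
\end{proof}

\subsection{Period rings}\label{ss:per}
A \emph{test field} is an algebraically closed field $K$ of characteristic $p$ that is complete for a nontrivial real valuation $v$. Its valuation ring, maximal ideal and residue field are denoted by $\cO_K$, $\frm_K$ and $\kappa$. Let $B^b\subseteq W(K)[1/p]$ be the ring of sums $\sum_{j\gg-\infty}p^j[x_j]$ with $v(x_j)$ bounded below. Put
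\[
w\Big(\sum_j p^j[x_j]\Big)=\min_j\big(j+v(x_j)\big).
\]
Let $B=B(K)$ be the Fargues--Fontaine ring, that is, the completion of $B^b$ for all the Gauss norms. It has a Frobenius $\varphi$.

Let $F_0$ be the maximal unramified subextension of $F$, let $f_0=[F_0:\Qp]$, and let $\pi$ be a uniformizer of $F$. Embed $F_0$ in $W(\overline{\mathbb F}_p)[1/p]\subseteq B$, and put
\[
B_F=B\otimes_{F_0}F,\qquad \varphi_F=\varphi^{f_0}\otimes1,\qquad P_j=B_F^{\varphi_F=\pi^j},\qquad P=\bigoplus_{j\ge0}P_j.
\]
These constructions are functorial in $K$. We use the following results of Fargues and Fontaine \cite[\S1.4, \S1.6, Chapitre 4, Th\'eor\`eme 6.2.1]{FF}.

\begin{Thm}\label{thm:FF}\leavevmode
\begin{enumerate}
\item The function $w$ extends continuously to a valuation on $B$, and $w(x)<\infty$ for $x\ne0$.
\item The map $x\mapsto\log[x]=\sum_{l\ge1}(-1)^{l-1}([x]-1)^l/l$ is an isomorphism of $\Zp$-modules $1+\frm_K\to B^{\varphi=p}$.
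\item Every element of $P_1$ has the form $\sum_{j\in\mathbb Z}\pi^j[z^{p^{-f_0j}}]$ with $z\in\frm_K$.
\item The ring $P$ is a domain and $P_0=F$. For $j\ge1$, every nonzero element of $P_j$ is a product of $j$ elements of $P_1$, uniquely up to order and factors in $F^\times$.
\end{enumerate}
\end{Thm}

Galois descent for $F_0/\Qp$ gives $F\otimes_{\Qp}B^{\varphi=p^j}=B_F^{\varphi_F=p^{f_0j}}$. Write $p^{f_0}=u\pi^f$, and choose a unit $a$ of $W(\overline{\mathbb F}_p)\otimes_{\cO_{F_0}}\cO_F$ with $\varphi_F(a)=u^{-1}a$. Multiplication by $a^j$ gives identifications
\begin{equation}\label{eq:deg}
F\otimes_{\Qp}B^{\varphi=p^j}\simeq P_{jf}.
\end{equation}
They are compatible with products and with passage to a test subfield of $K$.

Fix the irrational number $\omega=\sqrt2>1$, and let $\widehat B$ be the completion of $B$ for $w$. Finite sums $\sum p^j[x_j]$ are dense in $\widehat B$.

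\begin{Lem}\label{lem:field}\leavevmode
\begin{enumerate}
\item If $v(K^\times)=\mathbb Q\omega$, then $\widehat B$ is a field.
\item If $v(x-1)\ge\omega$, then the $l$-th term of the series $\log[x]$ has valuation at least $l/2$.
\end{enumerate}
\end{Lem}

\begin{proof}
In (1), the nonzero terms of a finite sum $\sum p^j[x_j]$ have distinct valuations. By density, every nonzero element of $\widehat B$ is therefore of the form $p^j[x](1+\eta)$ with $x\in K^\times$ and $w(\eta)>0$. Such an element is invertible. In (2), the element $[x]-1$ lies in $W(\cO_K)$ and has zeroth coordinate $x-1$. Thus $w([x]-1)\ge1$, while $w(l)\le l/2$.
\end{proof}

\subsection{Characters and coadjoint orbits}
Let $G$ be uniform and $K$ a test field. A \emph{character} is a $\Zp$-linear map $\chi:L\to1+\frm_K$. It is determined by the elements $y_i(\chi)=\chi(\xi_i)-1$, which can be chosen freely in $\frm_K$. We call $\chi$ \emph{normalized} if $\min_iv(y_i(\chi))=\omega$. In that case $v(\chi(\xi)-1)\ge\omega$ for all $\xi\in L$.

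A character extends to a $K$-algebra homomorphism $K[L]\to K$. If $k\subseteq\cO_K$, it also extends to a continuous $k$-algebra homomorphism $S\to\cO_K$. Both extensions are denoted by $\chi$. For $g\in G$ we put $\chi^g=\chi\circ\Ad g$.

\begin{definition}\label{def:char}
Let $\chi$ be a nontrivial character.
\begin{enumerate}
\item Let $\bar\chi\in\mathbb P^{d-1}(\kappa)$ be the reduction of $(y_1(\chi):\dots:y_d(\chi))$. Define $Z(\chi)\subseteq\mathbb A^d_k$ to be the zero set of the homogeneous polynomials in $\Fp[X]$ that vanish at $\bar\chi$.
\item Let $\lambda_\chi:\frg\to B^{\varphi=p}$ be the linear map with $\lambda_\chi(\xi)=\log[\chi(\xi)]$ for $\xi\in L$. Its coadjoint orbit $\cO_\chi$ enters only through its dimension, which we define by
\[
\dim\cO_\chi=\operatorname{rank}\Gamma(\chi),\qquad \Gamma(\chi)=\big(\lambda_\chi([\xi_i,\xi_j])\big)_{1\le i,j\le d}.
\]
\end{enumerate}
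\end{definition}

From the definition we have
\begin{equation}\label{eq:Z}
\dim Z(\chi)=1+\operatorname{trdeg}_{\Fp}\Fp(\bar\chi).
\end{equation}

\subsection{Small orbits}
Let $\frg$ be split simple over $\Qp$. By \cite{AW,AJ} and Lemma \ref{lem:gk}(3), the least positive GK dimension of a finitely generated $E[[G]]$-module lies between the two rows of Table \ref{tab}.

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.4}
\setlength\tabcolsep{4pt}
\begin{tabular}{c|ccccccccc}
\hline
&$A_n$&$B_n$&$C_n$&$D_n$&$E_6$&$E_7$&$E_8$&$F_4$&$G_2$\\ \hline
$r$&$n$&$2n-2$&$n$&$2n-3$&11&17&29&8&3\\ \hline
parabolic&$n$&$2n-1$&$2n-1$&$2n-2$&16&27&57&15&5\\ \hline
\end{tabular}
\medskip
\caption{The bound $r$ and the least codimension of a proper parabolic subalgebra}\label{tab}
\end{table}

\begin{Lem}\label{lem:orb}
Work over an algebraically closed field of characteristic zero.
\begin{enumerate}
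\item Let $n\ge2$ and $0\ne x\in\mathfrak{sp}_{2n}$. If the orbit of $x$ has dimension less than $4n-2$, then $x$ has rank one and its orbit has dimension $2n$.
\item Let $n\ge4$ and $0\ne x\in\mathfrak{sl}_n$. If the orbit of $x$ has dimension less than $4n-8$, then $x-c$ has rank one for some scalar $c$, and the orbit has dimension $2n-2$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The Grassmannian of isotropic $j$-planes has dimension $j(2n-j)-j(j-1)/2\ge2n-1$. Hence every proper Levi subalgebra has codimension at least $4n-2$, and the semisimple part of $x$ is zero. A symplectic partition other than $[1^{2n}]$ and $[2,1^{2n-2}]$ dominates $[2^2,1^{2n-4}]$. The orbits with partitions $[2,1^{2n-2}]$ and $[2^2,1^{2n-4}]$ have dimensions $2n$ and $4n-2$ \cite[Chapter 6]{CM}. This proves (1).

(2) The centralizer of $x$ in $\mathfrak{gl}_n$ has dimension $\sum\mu_i^2$, for a partition $\mu$ of $n$ whose largest part is the largest dimension of an eigenspace of $x$. If $\mu_1\le n-2$, then $\sum\mu_i^2\le(n-2)^2+4$, and the orbit has dimension at least $4n-8$. Thus $\mu=(n-1,1)$.
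\end{proof}

\section{Functions on the orbit of a character}

In this section $G$ is uniform. An element $s\in S$ gives a function $g\mapsto\chi^g(s)$. We show that, if $\Gamma(\chi)$ has a large minor of bounded valuation, then the elements $s$ for which this function is very small form a subspace of large codimension. This replaces the count of conjugate characters in Clifford theory, as used for complex representations in \cite{Ho}.

The first lemma takes functions from characteristic zero to characteristic $p$.

\begin{Lem}\label{lem:digit}
Let $Q=\sum_\xi Q_\xi\delta_\xi\in\widehat B[L]$ with all $w(Q_\xi)\ge0$, and let $m\ge1$. There are $A_0,\dots,A_{m-1}\in K[L]$ with the following properties.
\begin{enumerate}
\item The coefficients of $A_l$ have valuation at least $-lp^l$.
\item Suppose that a character $\psi$ and an element $b\in\Zp=W(\Fp)$ satisfy
\[
w\Big(\sum_\xi Q_\xi[\psi(\xi)]-b\Big)\ge m.
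\]
Then $\psi(A_l)$ lies in $\cO_K$ and reduces to the $l$-th Witt coordinate of $b$.
\end{enumerate}
\end{Lem}

\begin{proof}
We may change each $Q_\xi$ by an element of valuation at least $m$. So we may assume that $Q_\xi=\sum_jp^j[\theta_{j,\xi}]$ is a finite sum with $j+v(\theta_{j,\xi})\ge0$. Let $A_0,A_1,\dots$ be the Witt coordinates of
\[
A=\sum_\xi\sum_{j\ge0}p^j[\theta_{j,\xi}\delta_\xi]\in W(K[L]).
\]
The only possibly nonzero coordinate of $p^j[x]$ is $x^{p^j}$, in position $j$. Thus each summand satisfies the bounds in (1). The $l$-th addition polynomial has integer coefficients and is homogeneous of weight $p^l$, when the $i$-th coordinates are given weight $p^i$. Since $-ip^i\ge-lp^i$ for $i\le l$, the bounds are preserved by addition. This proves (1).

Let $W(\frm_K)$ be the kernel of $W(\cO_K)\to W(\kappa)$. The omitted terms $p^j[\theta_{j,\xi}\psi(\xi)]$ with $j<0$ lie in $W(\frm_K)[1/p]$. An element of $B^b$ of valuation at least $m$ lies in $W(\frm_K)[1/p]+p^mW(K)$, by the definition of $w$. Therefore
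\[
\psi(A)-b\in\big(W(\frm_K)[1/p]+p^mW(K)\big)\cap W(K)=W(\frm_K)+p^mW(K).
\]
Comparing the first $m$ Witt coordinates gives (2).
\end{proof}

\begin{Pro}\label{pro:count}
Fix integers $\rho\ge1$, $c_0\ge0$ and $D\ge2$. The following holds for every integer $c$ that is sufficiently large in terms of $p,\rho,c_0,D$.

Let $K$ be a test field with $k\subseteq\cO_K$ and $v(K^\times)=\mathbb Q\omega$. Let $\chi$ be a normalized character such that some $\rho\times\rho$ minor of $\Gamma(\chi)$ has valuation at most $c_0$. If $I\subseteq S$ is a $k$-subspace such that
\[
v(\chi^g(s))\ge p^{(D+1)c}\qquad\text{for all }s\in I,\ g\in G,
\]
then $\dim_kS/I\ge p^{\rho(D-1)c}$.
\end{Pro}

\begin{proof}
Write $\lambda=\lambda_\chi$. By Lemma \ref{lem:field}, $\widehat B$ is a field and $\lambda(L)$ lies in its valuation ring $\widehat B^\circ$. Choose $\alpha_1,\dots,\alpha_\rho$ and $\beta_1,\dots,\beta_\rho$ among the $\xi_i$ so that $\Delta=(\lambda([\alpha_i,\beta_j]))$ satisfies $w(\det\Delta)\le c_0$. The entries of $\Delta^{-1}$ have valuation at least $-c_0$.

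For a row vector $b\in p^c\Zp^\rho$, put
\[
\alpha(b)=\sum_ib_i\alpha_i,\qquad \chi_b=\chi^{\exp(p^{c_0}\alpha(b))},\qquad \lambda_b=\lambda_{\chi_b}=\lambda\circ\exp(p^{c_0}\ad\alpha(b)).
\]

First we recover $b$ from $\lambda_b$. Consider the row vector
\begin{align*}
\Phi(b)&=p^{-c_0}\big(\lambda_b(\beta_j)-\lambda(\beta_j)\big)_j\,\Delta^{-1}\\
&=b+\sum_{l\ge2}p^{c_0(l-1)}\Big(\lambda\Big(\frac{(\ad\alpha(b))^l\beta_j}{l!}\Big)\Big)_j\,\Delta^{-1}.
\end{align*}
Since $[L,L]\subseteq pL$ and $p^l/l!\in\Zp$, this is a power series in $b$ with coefficients in $\widehat B^\circ$. Its linear part is the identity, so it has a compositional inverse $\Psi$ with coefficients in $\widehat B^\circ$. We have $b=\Psi(\Phi(b))$, and the entries of $\Phi(b)$ have valuation at least $c$. Discard the terms of $\Psi$ of degree at least $D$. We obtain polynomials $\Theta_1,\dots,\Theta_\rho$ of degree less than $D$, independent of $b$ and with coefficients of valuation at least $-2c_0D$, such that
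\begin{equation}\label{eq:inv}
w\big(\Theta_i(\lambda_b(\beta_1),\dots,\lambda_b(\beta_\rho))-b_i\big)\ge Dc.
\end{equation}

Next we pass to the group algebra. Put $l_0=2D(c+2c_0)$ and
\[
\ell(T)=\sum_{l=1}^{l_0}(-1)^{l-1}\frac{(T-1)^l}{l},\qquad Q_i=\Theta_i\big(\ell(\delta_{\beta_1}),\dots,\ell(\delta_{\beta_\rho})\big)\in\widehat B[L].
\]
By Lemma \ref{lem:field}(2), the elements $\lambda_b(\beta_j)$ and $\ell([\chi_b(\beta_j)])$ lie in $\widehat B^\circ$, and their difference has valuation at least $Dc+2c_0D$. So \eqref{eq:inv} remains true when the first is replaced by the second. The coefficients of $Q_i$ have valuation at least $-a$, where
\[
a=\lceil2c_0D+D\log_pl_0\rceil=O(\log c).
\]

Apply Lemma \ref{lem:digit} to $p^aQ_i$ with $m=Dc+a$. For $1\le i\le\rho$ and $c\le l<Dc$, we obtain $A_{i,l+a}\in K[L]$ such that $\chi_b(A_{i,l+a})$ lies in $\cO_K$ and reduces to the $l$-th Witt coordinate of $b_i$, for every $b$. As $b$ varies, these coordinates take all values in $\Fp^{\rho(D-1)c}$.

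Let $U$ run over the $p^{\rho(D-1)c}$ monomials in the $A_{i,l+a}$ with all exponents at most $p-1$. The reductions of the functions $b\mapsto\chi_b(U)$ are linearly independent over $\kappa$. The coefficients of each $U$ have valuation at least
\[
-\rho(p-1)\sum_{l<m}lp^l\ \ge\ -\rho mp^m\ >\ -p^{(D+1)c},
\]
where the last inequality holds for large $c$.

Finally, suppose that $s_1,\dots,s_N\in S$ span $S/I$. Write each $\delta_\xi$ occurring in $U$ as a $k$-linear combination of the $s_j$ plus an element of $I$. By the hypothesis on $I$, there are $u_j\in K$, depending on $U$ but not on $b$, such that
\[
\chi_b(U)-\sum_{j=1}^Nu_j\chi_b(s_j)\in\frm_K\qquad\text{for all }b.
\]
Thus the matrix $(\chi_b(U))_{U,b}$ is congruent modulo $\frm_K$ to a matrix over $\cO_K$ of rank at most $N$. Its reduction has rank $p^{\rho(D-1)c}$, so $N\ge p^{\rho(D-1)c}$.
\end{proof}

\section{Associated varieties of Iwasawa modules}

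In this section we prove the following theorem. It holds for every uniform group.

\begin{Thm}\label{thm:av}
Let $G$ be uniform and let $M$ be a finitely generated $k[[G]]$-module with $e=\gkd M>0$. For every irreducible component $Z$ of $V(M)$, there is a nontrivial character $\chi$, with values in some test field, such that
\[
Z\subseteq Z(\chi)\qquad\text{and}\qquad\dim\cO_\chi\le2e.
\]
In particular, there is a nontrivial character $\chi$ with
\begin{equation}\label{eq:two}
\tfrac12\dim\cO_\chi\ \le\ \gkd M\ \le\ \dim Z(\chi).
\end{equation}
\end{Thm}

The formation of $\gr M$ commutes with extension of $k$, and $Z(\chi)$ is defined over $\Fp$. We may therefore assume that $k$ is infinite. Let $\frp\subseteq k[X]$ be the homogeneous prime ideal of $Z$. Since $Z\ne\{0\}$, we may number the basis so that $X_1\notin\frp$.

The next lemma is a standard argument on locally linearly dependent operators; compare \cite{BS}.

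\begin{Lem}\label{lem:cyc}
Let $V$ be an $S$-module of finite dimension over $k$. There is an ideal $I\subseteq S$ with $\dim_kS/I\le\dim_kV$ and $I^2V=0$.
\end{Lem}

\begin{proof}
Choose $u\in V$ with $\dim Su$ maximal, and put $I=\Ann(u)$. Let $s_1u,\dots,s_Nu$ be a basis of $Su$. Suppose that $su'\notin Su$ for some $s\in I$ and $u'\in V$. For all but finitely many $c\in k$, the vectors $s_j(u+cu')$ and $s(u+cu')=csu'$ are then linearly independent. This contradicts the choice of $u$. Hence $IV\subseteq Su$, and $I^2V\subseteq SIu=0$.
\end{proof}

\begin{Pro}\label{pro:lift}
There is a constant $C$ with the following property. For every $q=p^\nu\ge2d$, there exist a test field $K$ with $k\subseteq\cO_K$ and $v(K^\times)=\mathbb Q\omega$, a normalized character $\chi$, and an ideal $I\subseteq S$ such that:
\begin{enumerate}
\item $v\big(h(y_1(\chi),\dots,y_d(\chi))\big)=\omega\deg h$ for every homogeneous $h\in\Fp[X]$ with $h\notin\frp$;
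\item $\dim_kS/I\le Cq^{2e}$;
\item $v(\chi^g(s))\ge q/(4d)$ for all $s\in I$ and $g\in G$.
\end{enumerate}
\end{Pro}

\begin{proof}
\emph{Step 1: a module over the Rees algebra.} Put
\[
\cN_a=\frm^{aq}M/\frm^{aq+q^2}M,\qquad\cN=\bigoplus_{a\ge0}\cN_a.
\]
The group $G_{2\nu}$ acts trivially on $\cN_a$. By \eqref{eq:ab}, $\cN_a$ is a $G$-equivariant $S$-module on which $y_i$ acts as $g_i^q-1$. Multiplication by $g_i^q-1\in\frm^q$ also defines a map $Y_i:\cN_a\to\cN_{a+1}$. Since $(G_\nu,G_\nu)\subseteq G_{2\nu+1}$, we have
\[
g_i^qg_j^q-g_j^qg_i^q\in\frm^{pq^2}\subseteq\frm^{q^2+2q}.
\]
It follows that the $Y_i$ are $S$-linear, commute with each other, and satisfy $y_iY_j=y_jY_i$. Hence $\cN$ is a graded module over
\[
\cR=S[Y_1,\dots,Y_d]/(y_iY_j-y_jY_i).
\]
This is the Rees algebra $\bigoplus_a\frn^a$, because $y_1,\dots,y_d$ is a regular sequence.

Every monomial in $k[X]$ of degree $j\ge dq$ is divisible by some $X_i^q$. For such $j$ we get
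\[
\frm^jM=\sum_i(g_i^q-1)\frm^{j-q}M+\frm^{j+1}M.
\]
Therefore $\cN_a=\sum_iY_i\cN_{a-1}$ for $a\ge d$. Put $V=\cN_0\oplus\dots\oplus\cN_{d-1}$ and $J=\Ann_S(V)$. Then $J$ is $G$-stable, contains $y_1^q$, and annihilates all of $\cN$. By Lemma \ref{lem:gk}(1), we have $\dim_kV\le Cq^{2e}$ with $C$ independent of $q$. Lemma \ref{lem:cyc} gives an ideal $I$ that satisfies (2) and $I^2\subseteq J$.

\emph{Step 2: localization.} Let $\mathfrak Q\subseteq\cR$ be the inverse image of $\frp$ under
\[
\cR\longrightarrow\cR/\frn\cR=k[Y_1,\dots,Y_d]\longrightarrow k[X],\qquad Y_i\mapsto X_i^q.
\]
It is a homogeneous prime ideal that does not contain $Y_1$. Let $R$ be the local ring of $\operatorname{Proj}\cR$ at $\mathfrak Q$. Since $\operatorname{Proj}\cR$ is the blow-up of $\operatorname{Spec}S$ at its closed point, $R$ is a regular local ring of dimension at most $d$.

We claim that $y_1^{q-1}\notin JR$. Otherwise $y_1^{q-1}H\in J\cR$ for some $H\in\cR_a\setminus\mathfrak Q$, and so $y_1^{q-1}H$ annihilates $\cN$. Let $\bar H\notin\frp$ be the image of $H$ in $k[X]$. For $u\in M$, the element $y_1^{q-1}Hu\in\cN_a$ is represented in $\frm^{aq+q^2-q}M$, and its class in $\gr_{aq+q^2-q}M$ is
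\[
X_1^{q^2-q}\,\bar H\cdot(u+\frm M).
\]
This class must vanish, since $aq+q^2-q<aq+q^2$. As $\gr M$ is generated in degree zero, we obtain $X_1^{q^2-q}\bar H\in\Ann(\gr M)\subseteq\frp$. This is a contradiction.

\emph{Step 3: choice of a valuation.} We use the Brian\c con--Skoda theorem \cite{LS}, \cite[\S13.3]{HS}: if $\mathfrak a$ is an ideal in a regular local ring of dimension at most $d$, then the integral closure of $\mathfrak a^d$ is contained in $\mathfrak a$. Put $t=\lfloor(q-1)/d\rfloor\ge q/(2d)$. If $y_1^t$ were integral over $JR$, then $y_1^{td}\in JR$, contrary to Step 2.

By the valuative criterion for integral dependence \cite[\S6.8]{HS}, there is a discrete valuation $v$ of the fraction field of $R$, nonnegative on $R$, with
\[
v(s)>t\,v(y_1)\qquad\text{for all }s\in J.
\]
Taking $s=y_1^q$ shows that $v(y_1)>0$. Scale $v$ so that $v(y_1)=\omega$, and let $K$ be a completed algebraic closure of this valued field. Then $v(K^\times)=\mathbb Q\omega$. Since $y_i/y_1=Y_i/Y_1\in R$, we have $v(y_i)\ge\omega$ for all $i$. So the map $S\to\cO_K$ is continuous and comes from a normalized character $\chi$.

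Let $h\in\Fp[X]$ be homogeneous with $h\notin\frp$. Then $h(X_1^q,\dots,X_d^q)=h^q\notin\frp$. Hence $h(y)/y_1^{\deg h}=h(Y)/Y_1^{\deg h}$ is a unit of $R$, which proves (1). If $s\in I$ and $g\in G$, then $(\Ad(g)s)^2\in J$. Hence $v(\chi^g(s))\ge t\omega/2\ge q/(4d)$, which proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:av}]
Let $\chi_\nu$ and $I_\nu$ be given by Proposition \ref{pro:lift} for $q=p^\nu$, and put $\rho=2e+1$. We claim that every $\rho\times\rho$ minor $\mu$ of $\Gamma$ satisfies
\begin{equation}\label{eq:inf}
w(\mu(\chi_\nu))\longrightarrow\infty\qquad(\nu\to\infty).
\end{equation}
If not, there is an integer $c_0$ with $w(\mu(\chi_\nu))\le c_0$ for infinitely many $\nu$. Fix $D\ge2$ and put $c=\lfloor\nu/(D+2)\rfloor$. For large $\nu$ we have $p^{(D+1)c}\le p^\nu/(4d)$. For infinitely many $\nu$, Proposition \ref{pro:count} then gives
\[
Cp^{2e\nu}\ge\dim_kS/I_\nu\ge p^{\rho(D-1)c}.
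\]
Hence $2e\ge\rho(D-1)/(D+2)$. This fails for large $D$, so \eqref{eq:inf} holds.

We now take a limit. The ring $\Fp[y]=\Fp[y_1,\dots,y_d]$ is countable. After passing to a subsequence, we may assume that $v(\chi_\nu(h))$ converges in $[0,\infty]$ for every $h\in\Fp[y]$. The limit is a valuation on the quotient of $\Fp[y]$ by a prime ideal. Let $K$ be a completed algebraic closure of the fraction field of that quotient. The images of the $y_i$ define a normalized character $\chi$ with values in $K$, and
\begin{equation}\label{eq:lim}
v(\chi(h))=\lim_\nu v(\chi_\nu(h))\qquad\text{for all }h\in\Fp[y].
\end{equation}
Property (1) of Proposition \ref{pro:lift} passes to $\chi$. Thus every homogeneous $h\in\Fp[X]$ that vanishes at $\bar\chi$ lies in $\frp$. This means that $Z\subseteq Z(\chi)$.

It remains to show that $\mu(\chi)=0$ for each $\rho\times\rho$ minor $\mu$. For a polynomial $\Theta\in\mathbb Z[T_1,\dots,T_d]$ and a character $\psi$, write $\Theta[\psi]=\Theta([\psi(\xi_1)],\dots,[\psi(\xi_d)])$. Its Witt coordinates are $\psi(h_l)$, for polynomials $h_l\in\Fp[y]$ that do not depend on $\psi$. Hence
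\[
w(\Theta[\psi])=\min_{l\ge0}\big(l+p^{-l}v(\psi(h_l))\big).
\]
For a fixed $N$, the number $\min(w(\Theta[\psi]),N)$ involves only the terms with $l<N$. So \eqref{eq:lim} gives $w(\Theta[\chi])=\lim w(\Theta[\chi_\nu])$. By clearing denominators, the same holds when $\Theta$ has rational coefficients.

The minor $\mu(\psi)$ is a polynomial over $\Zp$ in the elements $\log[\psi(\xi_i)]$. By Lemma \ref{lem:field}(2), for every $N$ there is a polynomial $\Theta$ over $\mathbb Q$ such that $w(\mu(\psi)-\Theta[\psi])\ge N$ for all normalized characters $\psi$ over all test fields. Together with \eqref{eq:inf}, this gives $w(\mu(\chi))\ge N$ for every $N$. Hence $\mu(\chi)=0$ by Theorem \ref{thm:FF}(1), and $\dim\cO_\chi\le2e$.

To obtain \eqref{eq:two}, take $Z$ of dimension $e$.
\end{proof}

\section{Minimal modules for symplectic groups}

In this section we prove the main result. Recall that $f=[F:\Qp]$.

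\begin{Thm}\label{thm:C}
Let $G$ be a compact $p$-adic Lie group with Lie algebra $\mathfrak{sp}_{2n}(F)$, where $n\ge2$ and $f$ is odd. Let $\Omega$ be $k[[G]]$ or $E[[G]]$. Every infinite-dimensional finitely generated $\Omega$-module $M$ satisfies
\[
\gkd M\ge(2n-1)f,
\]
and equality holds for some $M$.
\end{Thm}

We will show that the two inequalities in \eqref{eq:two} are incompatible when $\cO_\chi$ is minimal. The following preparation is also used in Section 6, so we let $\frg$ be either $\mathfrak{sp}_{2n}(F)$ or $\mathfrak{sl}_n(F)$, with $G$ uniform.

Let $\chi$ be a nontrivial character. The form $\operatorname{Tr}_{F/\Qp}\operatorname{tr}(xy)$ and the identification \eqref{eq:deg} turn $\lambda_\chi$ into a matrix
\[
\Lambda_\chi\in\frg\otimes_{\Qp}B^{\varphi=p}=\frg\otimes_FP_f.
\]
It is nonzero by Theorem \ref{thm:FF}(2). Let $\mathbb K$ be the fraction field of $\bigoplus_jB^{\varphi=p^j}$. Since $P$ is a domain, \eqref{eq:deg} shows that $\mathbb K_F=F\otimes_{\Qp}\mathbb K$ is a field of degree $f$ over $\mathbb K$. The rank of $\Gamma(\chi)$ is the rank over $\mathbb K$ of $\ad\Lambda_\chi$, and this map is $\mathbb K_F$-linear. Therefore
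\begin{equation}\label{eq:f}
\dim\cO_\chi=f\cdot\dim\cO(\Lambda_\chi),
\end{equation}
where $\cO(\Lambda_\chi)$ is the adjoint orbit in $\mathfrak{sp}_{2n}$ or $\mathfrak{sl}_n$ over an algebraic closure of $\mathbb K_F$.

\begin{Lem}\label{lem:par}
Suppose that the entries of $\Lambda_\chi$ are polynomials over $F$ in finitely many homogeneous elements of $P$, whose degrees have sum $N$. Then $\dim Z(\chi)\le N$.
\end{Lem}

\begin{proof}
By Theorem \ref{thm:FF}(4), the entries are polynomials over $F$ in at most $N$ nonzero elements of $P_1$. At least one such element occurs, because $\Lambda_\chi\ne0$ and $f>0$. Let $z_1,z_2,\dots$ be the corresponding nonzero elements of $\frm_K$ in Theorem \ref{thm:FF}(3). Let $K_0\subseteq K$ be the completion of the algebraic closure of $\Fp(z_1,z_2,\dots)$.

Then $K_0$ is a test field, and $\lambda_\chi$ takes values in $B(K_0)^{\varphi=p}$. Theorem \ref{thm:FF}(2), applied to $K_0$ and to $K$, shows that $\chi$ takes values in $K_0$. So $\bar\chi$ is defined over the residue field $\kappa_0$ of $K_0$.

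Abhyankar's inequality for the valued field $\Fp(z_1,z_2,\dots)$ says that the transcendence degree of its residue field plus the rational rank of its value group is at most $N$. The rational rank is at least one. Algebraic extension and completion do not change the transcendence degree of the residue field. Hence $\operatorname{trdeg}_{\Fp}\kappa_0\le N-1$, and \eqref{eq:Z} gives the result.
\end{proof}

\begin{Lem}\label{lem:rk1}
Let $(x_{ij})$ be a matrix of rank one with entries in $P_f$.
\begin{enumerate}
\item There is an integer $0\le a\le f$ such that $x_{ij}=u_iu'_j$ with $u_i\in P_a$ and $u'_j\in P_{f-a}$.
\item If the matrix is symmetric, there is an integer $0\le a\le f/2$ such that $x_{ij}=tu_iu_j$ with $u_i\in P_a$ and $t\in P_{f-2a}$.
\end{enumerate}
\end{Lem}

\begin{proof}
By Theorem \ref{thm:FF}(4), homogeneous elements of $P$ have greatest common divisors. Divide a nonzero column by the greatest common divisor of its entries. This gives a vector $u$ with coprime entries in some $P_a$. By unique factorization, a nonzero vector with entries in $P_b$ that is proportional to $u$ equals $tu$ with $t\in P_{b-a}$; in particular $b\ge a$. Applying this to each column gives (1). If the matrix is symmetric, then $u'$ is proportional to $u$, and applying it to $u'$ gives (2).
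\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The stabilizer in $\frg$ of a line in $F^{2n}$ has codimension $(2n-1)f$ over $\Qp$. So this value is attained, by Lemma \ref{lem:gk}(3).

For the lower bound, we may assume that $\Omega=k[[G]]$ by Lemma \ref{lem:gk}(2). After restriction to an open subgroup, we may also assume that $G$ is uniform. Suppose that $0<\gkd M<(2n-1)f$, and choose $\chi$ as in \eqref{eq:two}.

By \eqref{eq:f}, we have $\dim\cO(\Lambda_\chi)<4n-2$. Lemma \ref{lem:orb}(1) shows that $\Lambda_\chi$ has rank one and that $\dim\cO_\chi=2nf$. Multiplication by the Gram matrix of the symplectic form turns $\Lambda_\chi$ into a symmetric matrix of rank one. By Lemma \ref{lem:rk1}(2), this matrix is $(tu_iu_j)$ with $u_1,\dots,u_{2n}\in P_a$ and $t\in P_{f-2a}$. Since $f$ is odd, we have $2a\le f-1$. Lemma \ref{lem:par} gives
\[
\dim Z(\chi)\le2na+(f-2a)\le f+(n-1)(f-1)=nf-(n-1).
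\]
Now \eqref{eq:two} yields $nf\le\gkd M\le nf-(n-1)$. This is impossible for $n\ge2$.
\end{proof}

\begin{example}
Let $F=\Qp$. Then $a=0$ in the proof, so a matrix $\Lambda_\chi$ of rank one is a single period times a rational matrix. The cone $Z(\chi)$ is then a line, whereas a module of GK dimension $n$ would require $\dim Z(\chi)\ge n$. For instance, $\mathrm{Sp}_4(\Zp)$ has $r=2$, but it has no admissible Banach or mod $p$ representation of GK dimension $2$.
\end{example}

\begin{Rem}
If $f$ is even, then $a=f/2$ is allowed. The estimate becomes $\dim Z(\chi)\le nf$, and there is no contradiction. In this case the proof shows only that a positive GK dimension below $(2n-1)f$ must equal $nf$.
\end{Rem}

Ardakov \cite{Ar} proved that the Krull dimension of $\Fp[[G]]$ is at least the greatest length of a chain of subalgebras of $\frg$. Whether equality holds is asked in \cite{AB}; see \cite{Ar,Ti} for known cases. Part (1) below adds the case of $\mathfrak{sp}_4(\Qp)$.

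\begin{Cor}
Keep the hypotheses of Theorem \ref{thm:C}.
\begin{enumerate}
\item The Krull dimension of $\Fp[[G]]$ is at most $\dim G-(2n-1)f+1$. It equals $8$ when $\frg=\mathfrak{sp}_4(\Qp)$.
\item An admissible smooth $k$-representation of $\mathrm{Sp}_{2n}(F)$ whose dual has GK dimension at most $(2n-1)f$ has finite length.
\end{enumerate}
\end{Cor}

\begin{proof}
(1) In a descending chain of submodules of $M$, all but finitely many nonzero factors have smaller GK dimension than $M$ \cite[\S2.5]{AW}. By induction, the Krull dimension of $M$ is at most the number of integers below $\gkd M$ that occur as GK dimensions. This gives the upper bound, which is $8$ for $\mathfrak{sp}_4(\Qp)$. That algebra has a chain of subalgebras of dimensions $0,1,\dots,6,7,10$, passing through a Borel and a parabolic subalgebra. So equality follows from \cite{Ar}.

(2) The group $\mathrm{Sp}_{2n}(F)$ has no proper open normal subgroup, so it acts trivially on its finite-dimensional smooth representations. For such a group, \cite[Theorem 1.3]{Ti} states that an admissible representation of least positive GK dimension has finite length. Now apply Theorem \ref{thm:C}.
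\end{proof}

\section{Small modules for special linear groups}

In type $A$ the two inequalities in \eqref{eq:two} are compatible, and they determine all the small GK dimensions.

\begin{Thm}\label{thm:A}
Let $G$ be a compact $p$-adic Lie group with Lie algebra $\mathfrak{sl}_n(F)$, where $n\ge5$. Let $\Omega$ be $k[[G]]$ or $E[[G]]$. An integer $e$ with $0<e<(2n-4)f$ is the GK dimension of a finitely generated $\Omega$-module if and only if $(n-1)f\le e\le nf$.
\end{Thm}

\begin{proof}
The stabilizer of a line in $F^n$ has codimension $(n-1)f$ and has an abelian quotient of dimension $f$. It therefore contains $\Qp$-subalgebras of every codimension in $\frg$ from $(n-1)f$ to $nf$. These values occur by Lemma \ref{lem:gk}(3).

Conversely, suppose that $\gkd M=e$. As before, we may assume that $G$ is uniform and $\Omega=k[[G]]$. Choose $\chi$ as in \eqref{eq:two}, and write $\Lambda_\chi=(x_{ij})$. By \eqref{eq:f} and Lemma \ref{lem:orb}(2), we have $\dim\cO_\chi=2(n-1)f$, and $\Lambda_\chi-c$ has rank one for some $c$ algebraic over $\mathbb K_F$. In particular $e\ge(n-1)f$.

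We claim that $c\in P_f$. This is clear if $\Lambda_\chi$ is diagonal. Otherwise, choose $i\ne j$ with $x_{ij}\ne0$, and choose $l\ne i,j$. The vanishing of a $2\times2$ minor gives $(x_{ll}-c)x_{ij}=x_{il}x_{lj}$. So $c$ is a quotient of homogeneous elements of $P$ whose degrees differ by $f$. It is also a root of the characteristic polynomial of $\Lambda_\chi$, which is monic with homogeneous coefficients. If $c\ne0$, write it in lowest terms. Its denominator divides a power of its numerator, so it is a unit by Theorem \ref{thm:FF}(4). This proves the claim.

By Lemma \ref{lem:rk1}(1), we have $\Lambda_\chi-c=(u_iu'_j)$ with $u_i\in P_a$ and $u'_j\in P_{f-a}$. Taking traces gives $c=-\frac1n\sum_iu_iu'_i$. Lemma \ref{lem:par} and \eqref{eq:two} now give
\[
e\le\dim Z(\chi)\le na+n(f-a)=nf.\qedhere
\]
\end{proof}

\begin{example}
The value $(2n-4)f$ also occurs, as the codimension of the stabilizer of a plane. So for $\mathrm{SL}_{10}(\Zp)$, the GK dimensions up to $16$ are exactly $0$, $9$, $10$ and $16$.
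\end{example}

\end{document}
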